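\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{HAMILTON DECOMPOSITIONS OF CIRCULANT GRAPHS OF LARGE DEGREE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alspach conjectured in 1984 that every connected Cayley graph on a finite abelian group has a Hamilton decomposition. We prove this for every circulant graph whose degree exceeds an absolute constant. More generally, we prove it for abelian groups generated by $\rho$ elements whenever the degree is large compared to $\rho$. The bound on the degree is independent of the order of the graph, and no expansion is assumed.
\end{abstract}

\maketitle

\section{Introduction}

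A $d$-regular graph has a \emph{Hamilton decomposition} if it contains $\lfloor d/2\rfloor$ edge-disjoint Hamilton cycles. (For odd $d$, the uncovered edges form a perfect matching.) The subject goes back to Walecki, who found such decompositions of complete graphs. Complete graphs are \emph{circulant graphs}, i.e.~Cayley graphs on cyclic groups, and Alspach~\cite{Al} proposed the following extension of Walecki's theorem.

\begin{conjecture}\label{conj}
Every connected Cayley graph on a finite abelian group has a Hamilton decomposition.
\end{conjecture}

Bermond, Favaron and Mah\'eo~\cite{BFM} proved this for degree $4$, and Westlund, Liu and Kreher~\cite{WLK} for degree $6$ and odd order. Liu~\cite{Liu1,Liu2} settled the case of minimal generating sets, under an extra condition if the order is even. The conjecture is also known for some special orders, such as squares of primes~\cite{ABK}. (See~\cite{LPLM} for recent work on a directed analogue.) It does not extend to vertex-transitive graphs, even of large degree~\cite{BD}.

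A different line of research concerns expanders. Osthus and Staden~\cite{OS} found approximate Hamilton decompositions of regular robust outexpanders of linear degree. Using this, K\"uhn and Osthus~\cite{KO1,KO2} obtained exact decompositions of such digraphs and graphs. This covers many dense Cayley graphs. However, a circulant graph may be very sparse, and even a dense one may have an edge cut no larger than its degree. Our main result makes no assumption of this kind.

\begin{theorem}\label{main}
For every $\rho\in\mathbb N$ there exists $d_0$ for which the following holds. Suppose that
\begin{itemize}
\item[(i)] $\Gamma$ is a finite abelian group which can be generated by $\rho$ elements;
\item[(ii)] $G$ is a connected Cayley graph on $\Gamma$ of degree $d\ge d_0$.
\end{itemize}
Then $G$ has a Hamilton decomposition.
\end{theorem}

Note that $\rho$ restricts the group only, and not the connection set. The case $\rho=1$ reads as follows.

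\begin{corollary}
There is an absolute constant $d_0$ such that every connected circulant graph of degree at least $d_0$ has a Hamilton decomposition.
\end{corollary}

As far as we know, this is new even when the degree is linear in the order. It falls short of Conjecture~\ref{conj} in two respects: we do not cover small degrees, nor groups which need many generators compared to the degree.

Our strategy is adapted from~\cite{OS}. There the graph is first split into factors, the edges needed to connect each factor are allocated in advance, and the cycles are then merged by changes which are so localised that different mergers do not interfere. We replace the regular pairs used for merging in~\cite{OS} by grids of bounded size. Switching on $4$-cycles, and the zigzag in Section~\ref{sec:cells}, are classical for Cayley graphs and products (see~\cite{AS,BFM,Liu1}). Lemma~\ref{three} is a form of Xuong's idea~\cite{Xu} of adding edges to an embedded graph in adjacent pairs.

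Section~\ref{sec:sketch} outlines the argument and Section~\ref{sec:tools} contains notation and the results which we quote. In Section~\ref{sec:merge} we develop the tools for merging cycles. Theorem~\ref{main} is proved in Section~\ref{sec:proof}.

\section{Sketch of the proof of Theorem~\ref{main}}\label{sec:sketch}

The generators split $G$ into $2$-factors, which we view as colours. Exchanging the colours on a suitable $4$-cycle merges two cycles of one colour, but it may split a cycle of the other. The key point is that this can be repaired inside a three-dimensional grid of bounded size, whatever the colouring looks like elsewhere (Lemma~\ref{box}). So it suffices to find, for each colour, a spanning tree of such mergers, with all the grids edge-disjoint. A theorem of Aharoni and Berger provides these if many mergers are available across every cut.

There are two obstacles. Firstly, a generator of small order gives cycles which have too few edges for this approach. There are only boundedly many such generators, and we lengthen their cycles at the outset (Section~\ref{sec:cells}). Secondly, almost all generators may lie in a subgroup $H$ of order $O(d)$. Then almost every edge between the cosets of $H$ may be needed by a different colour, which leaves no room for grids. In Sections~\ref{sec:light}--\ref{sec:serve} we therefore give each colour its edges between the cosets in advance. The merging in Section~\ref{sec:final} then only uses directions in $H$.

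\section{Notation and tools}\label{sec:tools}

\subsection{Notation}
We write $\Gamma$ additively. The connection set $S=-S\subseteq\Gamma\setminus\{0\}$ generates $\Gamma$ and has size $d$. The edge $\{x,x+u\}$ has \emph{direction} $u$, and also $-u$. A \emph{$u$-line} is a component of the graph formed by all edges of direction $u$. We will often use that
\begin{equation}\label{roots}
\text{for $i\ne0$ and $z\in\Gamma$, the equation $iw=z$ has at most $|i|^\rho$ solutions.}
\end{equation}
We write $a\ll b$ if $a$ is sufficiently small in terms of $b$, and choose constants in a hierarchy from right to left. Implicit constants in $O(\cdot)$ and $\Omega(\cdot)$ never depend on $d$ or $|\Gamma|$.

\subsection{Probabilistic tools}
We use two standard facts (see~\cite{ASp}). Suppose that a function of $O(d)$ independent variables changes by $O(1)$ when one variable is changed. Then for fixed $\varepsilon>0$ it deviates from its mean by more than $\varepsilon d$ with probability $e^{-\Omega(d)}$. The Local Lemma states that events of probability at most $p$ can all be avoided if each is mutually independent of all but $D$ others and $ep(D+1)\le1$.

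\subsection{Spanning trees with conflicts}
\begin{theorem}\label{AB}
Let $J_1,\dots,J_k$ be edge-disjoint multigraphs, and suppose that each of their edges is in conflict with at most $\Delta\ge1$ others. If each $J_i$ is $4\Delta$-edge-connected or has one vertex, then there are spanning trees $T_i\subseteq J_i$ whose union contains no two conflicting edges.
\end{theorem}

This combines three known results. By the theorem of Nash-Williams and Tutte~\cite{NW,Tu}, the direct sum $M$ of the cycle matroids has $2\Delta$ disjoint bases. So for every set $U$ of edges, the contraction of $M$ to $U$ has rank at most $|U|/2\Delta$. The complex of conflict-free subsets of $U$ has topological connectivity $\eta\ge|U|/2\Delta$ (see~\cite{Me}). Aharoni and Berger~\cite[Theorem~4.5]{ABe} proved that a complex contains a basis of $M$ whenever $\eta$ is at least this rank for every $U$.

\section{Tools for merging cycles}\label{sec:merge}

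\subsection{Switches}
A \emph{square} is a $4$-cycle in which two opposite edges have one colour and the other two edges have a second colour. \emph{Switching} it means exchanging these colours. This preserves all degrees in both colours.

Suppose that a switch replaces the edges $ab,a'b'$ of a $2$-factor by $aa',bb'$. If $ab$ and $a'b'$ lie on different cycles, these are \emph{merged}. If they lie on a cycle which can be oriented to contain $a\to b$ and $a'\to b'$, we call them \emph{parallel}; then the vertex sets of the cycles do not change. Otherwise their cycle is \emph{split} into two, one containing $a$ and one containing $b$. We say that $Y'$ is \emph{coarser} than $Y$ if the vertex set of every cycle of $Y$ is contained in a cycle of $Y'$.

\begin{lemma}\label{repair}
Let $Q,Q'$ be disjoint paths in a $2$-factor $Y$. Let $\sigma,\sigma^-,\sigma^+$ be edge-disjoint squares. Suppose that $\sigma$ contains an edge $e$ of $Q$ and an edge of $Y$ outside $Q\cup Q'$. Suppose that each of $\sigma^-,\sigma^+$ contains an edge of $Q$ and an edge of $Q'$, where these edges of $Q$ lie on opposite sides of $e$. Switch $\sigma$, and then switch each of $\sigma^-,\sigma^+$ in turn if it merges two cycles of $Y$. Then the resulting $2$-factor is coarser than $Y$.
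\end{lemma}

\begin{proof}
Only $\sigma$ can split a cycle, and then each of the two new cycles contains an end of $e$. At the end, both ends of $e$ lie on the cycle which contains the vertices of $Q'$.
\end{proof}

\begin{lemma}\label{three}
Let $P_1,P_2,P_3$ be disjoint paths in a $2$-factor $Y$, and let $p$ be an end of an edge $e$ of $P_2$. For $i\in\{1,3\}$, let $\sigma_i$ be a square containing $e$ and an edge of $P_i$. Suppose that each $\sigma_i$ would split a cycle of $Y$. Then for some $i$, switching $\sigma_i$ leaves $p$ and $P_{4-i}$ on different cycles.
\end{lemma}

\begin{proof}
All three paths lie on one cycle. Follow it from $e$ through $p$, and let $P_i$ be the first of $P_1,P_3$ to be met. After switching $\sigma_i$, the cycle through $p$ consists of the stretch from $p$ to $\sigma_i$. This avoids $P_{4-i}$.
\end{proof}

\subsection{Merging cycles in a grid}

\begin{lemma}\label{box}
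There exists $N$ for which the following holds. Let $Y,Z,F$ be edge-disjoint $2$-factors of a graph which contains the grid on
$$\{(y,z,f)\in\mathbb Z^3: |y|,|z|\le20,\ |f|\le N\}.$$
Suppose that the grid edges in the three coordinate directions lie in $Y$, $Z$ and $F$ respectively, except possibly for the edge from $(0,0,0)$ to $(0,0,1)$. Then by switching squares of the grid we can make each of $Y,Z,F$ coarser, so that all grid vertices lie on one cycle of $F$.
\end{lemma}

\begin{proof}
We call $f$ the \emph{height}, and the vertical lines of the grid \emph{pillars}. A \emph{chord} is a pair of adjacent pillars. A \emph{row} consists of the $41$ pillars with a given value of $y$, or of $z$.

\smallskip\noindent\emph{Step 1: a twisted path.}
Let $a_i:=iN/4$ for $i=1,2,3$, where $4\mid N$. Consider the pillars $p=(0,-1)$, $q=(0,0)$, $q'=(1,0)$ and $p'=(1,-1)$. Switch the following squares in order:
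\begin{itemize}
\item[(1)] the square on the chord $q,(0,1)$ between heights $a_2$ and $a_2+1$;
\item[(2)] the square on the chord $q',(1,1)$ between heights $a_2-1$ and $a_2$;
\item[(3)] the horizontal square on these four pillars at height $a_2$, whose colours are now $F$ and $Y$;
\item[(4)] the square on the chord $p,q$ between heights $a_1-1$ and $a_1$;
\item[(5)] the square on the chord $p',q'$ between heights $a_3$ and $a_3+1$.
\end{itemize}
Each switch involves $Y$ or $Z$, and we protect that colour by Lemma~\ref{repair}. For $Q$ we take a horizontal grid line of that colour at height $a_i$ through an edge of the square. For $Q'$ we take a line directly above or below $Q$ which avoids the square. The squares $\sigma^\pm$ lie between $Q$ and $Q'$, at distance $10$ on either side.

Now $F$ contains a path $P$ which runs down $p$ from $a_3$ to $a_1$, up $q$ to $a_2$, up $q'$ to $a_3$, and down $p'$ to $a_1$. The parts of these four pillars between heights $a_1$ and $a_3$ are \emph{reserved}.

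\smallskip\noindent\emph{Step 2: moves.}
Call the three heights centred at each of $0,a_1,a_2,a_3$ a \emph{barrier}. Each later move changes edges at three consecutive heights only, and these form a new barrier. The intervals of heights outside the barriers are \emph{zones}. Within a barrier, at most six pillars of any row are altered. A chord is \emph{open} in a zone if its pillars are not reserved there and lie on different cycles of $F$ there.

If more than one cycle of $F$ meets the grid, then some chord is open in some zone. Indeed, every vertex in a barrier is joined to a zone by a path of $F$. Both $P$ and the reserved parts outside $P$ continue in $F$ beyond $a_1$ or $a_3$. So every such cycle contains an unreserved piece of a pillar in some zone. The unreserved pieces in one zone are connected by chords, and consecutive zones are joined by an unaltered, unreserved pillar.

Let $g$ be an open chord and let $g'$ be another chord in the same row. Consider the three middle heights of the zone. Here the row carries three paths of $Y$ or of $Z$, and each chord carries two squares. If one of the squares on $g$ does not split a cycle of this horizontal colour, switch it. Otherwise, Lemma~\ref{three} lets us switch one square on $g$ so that the square on $g'$ at the other level merges the two resulting cycles; switch this too. We call this a \emph{move}. It makes the horizontal colour coarser. In $F$ the switch on $g$ merges two cycles. So either the number of cycles of $F$ drops and the move is \emph{successful}, or this number is unchanged and the switch on $g'$ has split a cycle.

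\smallskip\noindent\emph{Step 3: transporting an open chord.}
In this step $g'$ always avoids $p,q,q',p'$, so $P$ is unaffected.

To change rows, choose $g'$ to contain a pillar $r\notin g$. If the move is unsuccessful, the parts of $r$ above and below it lie on different cycles. So a chord at $r$ in the perpendicular row is open just above or just below the move. Thus in at most four moves we either succeed or obtain an open chord in any prescribed row, within the original zone.

To cross an adjacent barrier, take three consecutive pillars $r_1,r_2,r_3$ in the row of $g$ which avoid $g,p,q,q',p'$ and are unaltered in the barrier. These exist as at most ten pillars of the row are excluded. After a switch on $g$, the order and the directions in which $F$ traverses the $r_i$ do not depend on which square on $g$ was used. If one of $r_1r_2$ and $r_2r_3$ would then not split a cycle, take it as $g'$ and succeed. Otherwise Lemma~\ref{three} gives a choice of $g'$ for which the third pillar and the part of $r_2$ facing the barrier end up on different cycles. They form an open chord beyond the barrier.

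\smallskip\noindent\emph{Step 4: using the twist.}
Consider the two zones next to the barrier at $a_2$. The path $P$ runs through both of them along $p$ and along $p'$. It also runs up $q$ in the lower zone and on up $q'$ in the upper zone. So if it traverses $p,q$ in opposite directions in the lower zone and $p',q'$ in opposite directions in the upper zone, then it traverses $p,p'$ in the same direction. Hence one of these three chords consists of parallel edges of $P$ throughout one of the two zones. Call it $g'$.

By Step 3, we either succeed or transport an open chord $g$ to this zone and to the row of $g'$. The move with $g$ and $g'$ is then successful. It at most reverses a segment of $P$, and it leaves the barrier at $a_2$ unchanged. So we may repeat this step until only one cycle of $F$ meets the grid.

At most $5\cdot41^2$ repetitions are needed. In each, the number of moves exceeds the current number of barriers by at most five. So the total number of moves is bounded independently of $N$. Each move divides a zone into two zones of at least a third of its length. Thus there is room for all moves if $N$ is large.
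\end{proof}

\section{The proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Choosing a subgroup}\label{sec:H}
Let $N$ be as in Lemma~\ref{box}, let $\pi:=10^{-16}$, and choose constants with
$$1/d_0\ll1/L'\ll1/C\ll1/q\ll1/C_0\ll\pi'\ll\eta\ll1/L\ll\delta\ll1/N,\pi,1/\rho .$$

Each pair $\pm s\in S$ of non-involutions defines a $2$-factor. We pair up the involutions in $S$, and each pair defines a $2$-factor consisting of $4$-cycles. These $2$-factors are our \emph{colours}. An unpaired involution defines the \emph{spare matching}. It may take part in switches, and it then remains a perfect matching. For each colour $c$, fix one of its directions $v_c$.

We say that $G$ is \emph{crowded} if there are a subgroup $H$ and $t\notin H$ with $S\setminus H=\{t,-t\}$ and $|S\cap H|\ge0.9|H|$. In this case fix $H$ and $t$. If $t$ is an involution and the number of involutions in $S$ is odd, we let $t$ define the spare matching. Otherwise we denote the colour with direction $t$ by $F_0$.

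A colour other than $F_0$ is \emph{short} if its cycles have length less than $L$. By~\eqref{roots} there are $O(1)$ short colours. Give each of them its own \emph{partner}, which is a colour other than $F_0$ whose direction has order at least $L^3$. Let $B\subseteq S$ consist of the directions of all colours which are neither short, nor partners, nor $F_0$.

If $G$ is not crowded, start with $H:=\langle B\rangle$. As long as $H$ has a proper subgroup of order at most $C_0d$ which contains all but at most $C_0$ elements of $B$, replace $H$ by this subgroup and $B$ by $B\cap H$. Each step at least halves $|H|$, while $|H|>|B|$. So there are at most $\log_2C_0+2$ steps. Whether or not $G$ is crowded, we now have the following.
\begin{itemize}
\item[(H)] $B$ generates $H$ and $|S\setminus B|\le q$. Every proper subgroup of $H$ which contains all but at most $C_0$ elements of $B$ has order greater than $C_0d$.
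\end{itemize}
Let $h:=|H|$. Colours with directions in $B$ are \emph{regular}. All other colours except $F_0$ are \emph{special}.

For $t\in S\setminus H$ and a coset $a$ of $H$, the $h$ edges $\{x,x+t\}$ with $x\in a$ form a \emph{bundle}. The cosets and the bundles are the vertices and edges of a connected multigraph $D$ with maximum degree at most $q$.

We assign a spanning tree $T_c$ of $D$ to each regular or special colour $c$. If $S\setminus H$ contains at most one pair $\pm t$, all colours get the same tree. Otherwise take $t_1,t_2\in S\setminus H$ with $t_1\ne\pm t_2$. Contract a maximal forest of bundles of direction $t_i$. Every non-loop edge then has a parallel translate by $t_i$, so the forest can be completed to a spanning tree in two edge-disjoint ways. This gives four trees, and no bundle lies in all of them. We distribute the colours evenly among these trees. So in this case
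\begin{equation}\label{load}
\text{every bundle lies in $T_c$ for at most $3d/8+3$ colours $c$.}
\end{equation}

\subsection{Lengthening short cycles}\label{sec:cells}
A short colour and its partner form a \emph{system}. The cycles of the short colour are the cosets of a subgroup $R$, and we call them \emph{columns}. Let $b:=v_c$, where $c$ is the partner. Translation by $b$ arranges the columns in cyclic sequences of length at least $L^2$. Between consecutive columns there is a \emph{gap}, which carries one square for each column edge. Every other special colour $c$ forms a system by itself, with $R=\{0\}$ and $b=v_c$; its columns are single vertices.

For each system with a short colour we make the following independent random choices. Divide each cyclic sequence of gaps into \emph{windows} of between $10L$ and $20L$ gaps, and pick a gap in each window uniformly. This gap is a \emph{break} unless the gap picked in the previous window is within distance $L$. The columns between two consecutive breaks form a \emph{cell}. So a cell has between $L$ and $60L$ columns.

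Each window also picks a uniformly random ordered pair $(f,f')$ of adjacent edges in one of its columns. In the successive gaps of the cell which begins in this window, we switch the squares on the translates of $f,f',f,f',\dots$ by multiples of $b$. There is one exception. If the first of these squares would be a translate by $2b$ of the last square of the preceding cell, we use the other edge adjacent to $f'$ in the first gap. No square is switched at a break.

Finally, in every system, divide the cyclic sequences of columns into blocks of between $1000$ and $2000$ columns, and \emph{mark} two random columns in each block. Marks always refer to the system under consideration. An edge is \emph{native} if it has kept its colour. For a special colour $c$, let
$$X_c:=\{x: x\text{ is marked and }\{x,x+v_c\}\text{ is native}\},$$
and let $\Lambda_c:=\{r+ib: r\in R,\ |i|\le1000L\}$. We refer to the cycles of the special colours at this stage as \emph{initial cycles}.

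\begin{claim}\label{long}
Every initial cycle of colour $c$ contains at least $L/2000$ points of $X_c$.
\end{claim}

In a short colour, the switches merge the columns of each cell into one cycle, and each column keeps a native edge of direction $v_c$. Now consider a partner. Consecutive switches in a cell use adjacent column edges. By induction on the number of gaps, the partner's edges in a cell thus form a single edge which turns back at the left end, a single edge which turns back at the right end, and paths from the left end to the right end. By our exception, two turning edges never close a cycle across a break. So every cycle passes through a whole cell, and it uses a native edge in each gap of this cell. For the remaining special colours the claim is immediate.

\begin{claim}\label{random}
There is an outcome in which, for all $x\in\Gamma$ and all special colours $c$, the following hold.
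\begin{itemize}
\item[(P1)] Suppose that $z_1,\dots,z_j$ with $j\le4$ have consecutive differences in $B$, and that no two of them differ by an element of $\Lambda_c$. Then for at least $\pi d$ elements $w\in B$, all $z_i+w$ lie in $X_c$.
\item[(P2)] For each $y\in S$, at least $\pi'd$ elements $w\in B$ satisfy $x+w,x+w+y\in X_c$. If $y$ is a direction of the system of $c$, we may also require these two points to lie on the same initial cycle.
\item[(P3)] Let $c'$ be regular or special, and suppose that $t\in S\setminus H$ is not a direction of a system containing $c'$. Then for at least $\pi'd$ elements $w\in B$, the $4$-cycle spanned by $v_{c'}$ and $t$ at $x+w$ is native, and none of its edges of special colour has an end in or next to a marked column.
\item[(P4)] For every path $Q$ of colour $c$ and length three, there are at least $\pi'd$ elements $w\in B$ for which $Q+w$ has colour $c$ and no marked vertex.
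\item[(P5)] For each direction $t$ of a system, there are numbers $p_j\ge0$ with sum $1$, one for each colour $j$ of the system, with the following property. For at least $(p_j-0.006)d$ elements $w\in B$, the edge $\{x+w,x+w+t\}$ has colour $j$ and no marked end.
\end{itemize}
\end{claim}

To prove this, we first bound the probability of each event for a fixed $w$. In a system with a short colour, each edge is native with probability $1-2/|R|+O(1/L)$, which is at least $1/4$. Marks are independent of colours, and each column is marked with probability between $1/1000$ and $1/500$. Points whose difference is outside $\Lambda_c$ depend on disjoint sets of choices. This gives the bounds required for (P1) and (P5).

For (P2)--(P4) we only need a positive lower bound in terms of $L$. Any given gap is a break with such a probability, and any two given columns can both be marked. Moreover, any two edges of the same direction can both be native:
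\begin{itemize}
\item For column edges in different columns, put a break between them and choose $f,f'$ in each cell to avoid the given edge, in an order which does not trigger the exception.
\item For two edges of one column, make this column the last of its cell, so that it loses only one edge.
\item For edges of direction $b$, put a break at the gap of the first one, and choose the square in the gap of the second one to avoid it.
\end{itemize}
Different systems are independent, so we obtain (P3) and the first part of (P2).

For the second part of (P2), the case $y=\pm v_c$ is immediate, since the two native edges then meet. If $c$ is short and $y\ne\pm v_c$, we can place both points in one cell. If $c$ is a partner and $y\in R$, let $\{x+w,x+w+y\}$ be the turning edge just before a break. For (P4), note that the colours of $Q$ are determined by a few consecutive gaps containing at most one break. Any configuration on these gaps can be reproduced at any other place. Here we consider every path $Q$ which has colour $c$ in some outcome.

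Each count in (P1)--(P5) is thus a sum of local indicators. It depends on $O(d)$ choices, each of which changes it by $O(1)$. Every choice affects $d^{O(1)}$ counts. So the claim follows from concentration and the Local Lemma.

\medskip
Fix such an outcome. In Sections~\ref{sec:damage}--\ref{sec:serve}, the special colours will only become coarser, and no edge of a system with a marked end will be changed.

\subsection{Controlling the damage}\label{sec:damage}
An edge with direction in $B$ is \emph{damaged} once it has been used in a switch or set aside for one. We say that $u\in B$ is \emph{blocked} at $x$ if some damaged edge of direction $u$ has an end $x+iu$ with $|i|\le L+1$. We will maintain the following conditions.
\begin{itemize}
\item[(D1)] Deleting the damaged edges from a line leaves components with at least $L$ vertices each.
\item[(D2)] At most $\eta d$ directions are blocked at any vertex.
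\item[(D3)] Each coset of $H$ contains at most $\eta d$ damaged edges of each direction.
\end{itemize}
Each step damages $O(1)$ edges, and each coset will contain $O(d)$ damaged edges. At the start of a step, call a vertex \emph{heavy} if at least $\eta d/3$ directions are blocked at it. Call a direction \emph{heavy} in a coset if it has at least $\eta d/3$ damaged edges there. So each coset has $O(1)$ heavy vertices and directions.

A step is \emph{permitted} if it preserves (D1), blocks no direction at a heavy vertex and damages no edge of a heavy direction. We allow three exceptions, which use terms from the subsections below.
\begin{itemize}
\item Edges damaged for a planned switch may block directions at the four vertices of that switch.
\item When a regular colour $c$ is given edges of a bundle, edges of direction $v_c$ may be damaged.
\item One translate of each side of a planned switch may be damaged.
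\end{itemize}
At any time each vertex lies in $O(1)$ planned switches, and each colour is served $O(1)$ times per coset. The last exception at most doubles the count in (D3). So permitted steps preserve (D1)--(D3). An edge of special colour or of the spare matching is \emph{untouched} if it has not changed since Section~\ref{sec:cells}.

\subsection{Connecting the cosets with few switches}\label{sec:light}
Here we treat all special colours $c$, and also all regular colours if $h\ge Cd$. Consider in turn each bundle of $T_c$ whose direction $t$ does not belong to a system containing $c$. We switch a square as in (P3) whose edges of direction $t$ lie in this bundle. We protect each special colour of the square by Lemma~\ref{repair}. For this, let $Q$ be the path of length three centred on one of its edges in the square. Let $Q'=Q+w$ be as in (P4), and let $\sigma^\pm$ be the squares between the end edges of $Q$ and of $Q'$.

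So we have to choose a position $x$ and two directions $w_1,w_2$, not all of which need be used. By (P3), double counting and (P4), there are at least $\pi'^3hd^2$ choices. We require that all special edges involved are untouched, that the squares and paths are disjoint as in Lemma~\ref{repair}, and that the step is permitted.

By~\eqref{roots}, coincidences among the edges of the step and heavy directions exclude $O(hd)$ choices. Each heavy vertex and each earlier step near the bundle excludes $O(d^2)$ choices. If $h<Cd$, there are $O(1)$ such earlier steps. If $h\ge Cd$, there are $O(d)$ of them, and the implicit constants for earlier steps do not depend on $C$. In both cases a valid choice remains.

Suppose that $F_0$ exists. We call its edges of direction $t$ which were used here \emph{fixed}. We can ensure that no two fixed edges meet or are joined by an edge of $F_0$ of another direction, as this excludes only $O(1)$ positions $x$.

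\subsection{Planning many switches}\label{sec:plan}
In Sections~\ref{sec:plan}--\ref{sec:serve} we assume that $H\ne\Gamma$ and $h<Cd$. A \emph{planned switch} in a bundle consists of two of its edges $\{x,x+t\}$ and $\{y,y+t\}$ which have the same colour, are untouched and not fixed, and satisfy $y-x\in B$. Its \emph{lower side} $\{x,y\}$ and its \emph{upper side} $\{x+t,y+t\}$ count as damaged. We regard the colour of the two bundle edges as having exchanged them for the two sides. The colour which receives the bundle edges is chosen in Section~\ref{sec:serve}.

We identify the edges of the bundle with their lower ends. Then its planned switches will form a matching $M$. By (D2) and~\eqref{roots}, for each $x$ all but $3\eta d$ of the pairs $xy$ with $y\in x+B$ are permitted.

\begin{claim}\label{match}
Let $U$ be a set of bundle edges of one colour which are available for planning. Suppose that $|(x+B)\cap U|\ge m$ for all $x\in U$. Then by permitted steps we can plan at least $\min\{m-4\eta d,\lfloor|U|/2\rfloor\}$ switches in $U$.

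Moreover, given a multigraph $A$ on the bundle with maximum degree at most two, we can ensure that no cycle of length at most $L'$ in $A\cup M$ contains an edge of $M$.
\end{claim}

The last requirement forbids $O(1)$ further partners for each $x$. Suppose that $M$ is too small and that no pair can be added to it. Take uncovered $x,x'\in U$. Each has at least $m-3\eta d$ allowed partners, all of them covered. So there are at least $2(m-3\eta d)-2|M|\ge\eta d$ ordered pairs $yz\in M$ for which both $xy$ and $x'z$ are allowed. Only $O(1)$ of these lead to a conflict between $xy$ and $x'z$. (Note that $y$ and $z$ are far apart in $A\cup M$ once $yz$ is removed.) Replacing $yz$ by $xy$ and $x'z$ enlarges $M$, which proves the claim.

\medskip
For the rest of this subsection, suppose that $G$ is not crowded. We treat the bundles one at a time. Let $j$ be one of the at most two colours which the bundle had at the end of Section~\ref{sec:cells}. Let $U_j$ be the set of its untouched edges of colour $j$ with no marked end. By (P5), each $x\in U_j$ has at least $(p_j-0.007)d$ neighbours in $U_j$. Double counting gives $|U_j|\ge(p_j-0.007)h$. (For the spare matching, this holds with $p_j=1$.)

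Define $A$ by joining bundle edges of colour $j$ which are consecutive along a current cycle of colour $j$, allowing loops. Applying Claim~\ref{match} for each $j$, we plan at least $0.98\min\{d,h/2\}$ switches.

Consider a resulting cycle of a special colour which contains exactly one side of some planned switch. It gives a closed walk in $A\cup M$ which uses an edge of $M$ exactly once. This walk has length greater than $L'$. So the cycle contains at least $L'/2$ edges which are either sides for this bundle or remaining edges of the bundle. There are $h$ such edges in total, and hence at most $2h/L'$ such cycles.

As long as some planned switch has its sides on different cycles, cancel it. This merges two of these cycles, so it happens at most $2h/L'$ times. Afterwards the two ends of every removed bundle edge lie on a common cycle. Thus the special colours have become coarser.

At least $0.97\min\{d,h/2\}$ planned switches remain. If $S\setminus H$ is a single pair $\pm t$, then $h>(d-2)/0.9$ as $G$ is not crowded, and so this number exceeds $d/2$. Otherwise it exceeds $0.48d$, as $h\ge d-q$. By~\eqref{load}, in both cases the following holds for each bundle.
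\begin{itemize}
\item[($*$)] It has at least $0.4d$ planned switches, and at least one for each regular colour $c$ such that $T_c$ contains the bundle.
\end{itemize}

\subsection{The crowded case}\label{sec:crowded}
Now suppose that $G$ is crowded. If $F_0$ exists and $h$ is odd, then $t$ is not an involution. In this case we declare one more edge of each bundle to be fixed, so that fixed edges still do not meet. These edges stay in $F_0$.

Apply Claim~\ref{match} with $m\ge0.89h$ to the edges of each bundle which have not been used or fixed. If $F_0$ exists, their number is even, so all of them are covered. Otherwise at most one is uncovered. There are at most $\lfloor(h-1)/2\rfloor$ regular and special colours in total. So ($*$) will hold provided that each bundle retains $\lfloor(h-1)/2\rfloor$ switches, counting those of Section~\ref{sec:light}. It remains to make $F_0$ a Hamilton cycle, if it exists.

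If $h$ is even, every cycle of $F_0$ now lies within a coset. If $h$ is odd, $D$ is a cycle and $F_0$ has one edge in each bundle. So in both cases at most one cycle of $F_0$ meets more than one coset.

Suppose that the lower sides in some bundle do not all lie on one cycle. Choose a lower side $xy$ whose cycle contains at most half of them. There are at least $h/4-O(1)$ lower sides $x'y'$ on other cycles. For all but at most $0.21h$ of these, both of the replacements
$$\{xy,x'y'\}\mapsto\{xx',yy'\}\quad\text{and}\quad\{xy,x'y'\}\mapsto\{xy',yx'\}$$
in $M$ are permitted. Fix such an $x'y'$. Either replacement merges the cycles of the two lower sides.

The two upper sides cannot lie one on each of these cycles, since both cycles would then meet two cosets. If the upper sides lie on different cycles, they are therefore merged as well. If they lie on the same cycle, then they are parallel for one of the two replacements. So we can reduce the number of cycles of $F_0$. The same argument applies with lower and upper exchanged.

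Eventually, for each bundle, all lower sides lie on one cycle of $F_0$ and so do all upper sides. By the choice of the fixed edges, every vertex lies on a side or is adjacent in $F_0$ to such a vertex in its own coset. If a coset meets two bundles, then some vertex in it lies on a side of each. So every coset is contained in one cycle of $F_0$.

If $h$ is odd, the remaining bundle edges show that $F_0$ is a Hamilton cycle. If $h$ is even, cancel one planned switch in each bundle of a spanning tree of $D$. This makes $F_0$ a Hamilton cycle and leaves at least $h/2-1$ switches in each bundle. We will not change $F_0$ again.

\subsection{Serving the regular colours}\label{sec:serve}
Consider a planned switch whose lower side $xy$ has direction $u$, and a regular colour $c$ with $v:=v_c\ne\pm u$. We can give both sides colour $c$ as follows. Choose $w\in B$. Switch the square spanned by $v$ and $w$ at $x$, then the one at $y$, and then the square $x,y,y+w,x+w$. Do the same in the upper coset. Carrying out the planned switch now gives the two bundle edges to $c$.

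Call the planned switch and $c$ \emph{compatible} if
\begin{itemize}
\item $u$ is not of the form $iv$ with $|i|\le L+2$;
\item $v$ is not blocked at any of the four vertices $z$ of the switch;
\item for these $z$, no vertex $z+iv$ with $0<|i|\le L+2$ is heavy.
\end{itemize}
In this case (D2), (D3) and~\eqref{roots} show that the above step is permitted for all but $100L\eta d$ choices of $w$. They also show that each planned switch is compatible with all but $5\eta d$ regular colours. Likewise, each regular colour is compatible with all but $20L\eta d$ planned switches of the bundle.

For each bundle, we assign distinct planned switches to the regular colours $c$ whose trees contain it, one colour at a time. By ($*$) there is an unassigned switch $\sigma_0$. Suppose that no unassigned switch is compatible with $c$. Then all but $20L\eta d$ switches are assigned. So some assigned pair $(\sigma,c')$ has $\sigma$ compatible with $c$ and $\sigma_0$ compatible with $c'$. Undo the recolouring for $(\sigma,c')$, and assign $\sigma$ to $c$ and $\sigma_0$ to $c'$. We choose the two directions $w$ in turn, with the first different from $\pm v_{c'}$.

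Finally, carry out all planned switches. In the unassigned ones, the sides still have their own regular colour, and this colour receives the bundle edges.

\subsection{Merging the cycles into Hamilton cycles}\label{sec:final}
We now return to the general case. For a regular colour $c$, let $X_c$ be the set of all $x$ for which $\{x,x+v_c\}$ is undamaged, and let $\Lambda_c:=\emptyset$. Its system consists of $c$ alone, and we read `initial cycle' as `current cycle'. By (D3), (P1) and (P2) also hold for $c$. By (D1) and Claim~\ref{long}, every cycle of every regular or special colour $c$ contains at least $L/2000$ points of $X_c$.

Fix such a colour $c$ and write $v:=v_c$. A pair $(x,u)$ is \emph{usable} if $u\in B\setminus\{\pm v\}$, if $x,x+u\in X_c$, and if $u$ is blocked at neither $x$ nor $x+v$. Then $x,x+v,x+v+u,x+u$ is a square. By (D2) and (D3), blocking excludes at most $\delta d$ directions $u$ for each $x$, and at most $\delta d$ points $x$ in each coset for each $u$.

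A \emph{gadget} for $c$ consists of a usable pair $(x,u)$ and $w,w'\in B\setminus\{\pm v\}$ such that
\begin{itemize}
\item the points $x+yw+zw'+fu$ with $|y|,|z|\le20$ and $|f|\le N$ are distinct, and so form a grid;
\item no edge of this grid is damaged;
\item the edge $\{x+v,x+v+u\}$ does not lie on a pillar with $(y,z)\neq(0,0)$.
\end{itemize}
The edges of the gadget are those of the grid and of the square. There are at most $K$ of them, where $K$ depends only on $N$.

Every usable pair extends to at least $d^2/2$ gadgets. Indeed, the first and third conditions exclude $O(d)$ pairs $(w,w')$ by~\eqref{roots}. The central pillar is undamaged. Any other given edge of the grid is damaged for at most $20^\rho\eta d^2$ pairs $(w,w')$. This follows from (D3) and~\eqref{roots} if the edge has direction $u$, and from (D2) otherwise.

A gadget allows us to \emph{merge the cycles of colour $c$ through $x$ and $x+u$ while making all other colours coarser}. To do so, switch the square. If both of its edges of direction $u$ lie on the central pillar, they are parallel and we are done. Otherwise apply Lemma~\ref{box}, with $F$ the colour of direction $u$. This returns $x$ and $x+u$ to a common cycle of $F$, and so repairs any split.

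Let $C_1:=16K^2$. We say that $(x,u)$ \emph{crosses} a set $W$ if exactly one of $x,x+u$ lies in $W$.

\begin{claim}\label{cut}
Let $W\notin\{\emptyset,\Gamma\}$ be a union of cycles of colour $c$. Then at least $C_1d$ usable pairs cross $W$.
\end{claim}

Suppose not. Call $x\in X_c$ \emph{good} if fewer than $\delta d$ usable pairs $(x,u)$ cross $W$. All but $C_1/\delta$ points of $X_c$ are good. Call $u\in B$ \emph{ordinary} if $u\notin\Lambda_c\cup\{\pm v\}$ and each of $\pm u$ occurs in fewer than $\delta d$ usable crossing pairs. All but $C_0$ elements of $B$ are ordinary. We first show the following.
\begin{itemize}
\item[($**$)] Let $z_1,\dots,z_j$ be as in (P1), with ordinary consecutive differences. If $z_1$ and $z_j$ are good, then they lie on the same side of $W$.
\end{itemize}
Indeed, there are $\pi d$ elements $w$ for which all $z_i+w$ lie in $X_c$. For all but $11\delta d$ of these, each step of the walk $z_1,z_1+w,z_2+w,\dots,z_j+w,z_j$ corresponds to a usable pair which does not cross $W$. (For the last step we use the pair $(z_j,w)$.)

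For $z\in\Gamma$, let $\mathcal N(z)$ be the set of good points $z+u$ with $u$ ordinary. By (P1), $|\mathcal N(z)|\ge\pi d/2$. By ($**$), two points of $\mathcal N(z)$ lie on the same side of $W$ unless their difference is in $\Lambda_c$. As $|\Lambda_c|=O(1)$, all of $\mathcal N(z)$ lies on one side, which we call $\phi(z)$. A good point $z$ lies on side $\phi(z)$, since it forms a usable non-crossing pair with most points of $\mathcal N(z)$.

If $u$ is ordinary, we can apply ($**$) to a sequence $z',z,z+u,z''$ with $z'\in\mathcal N(z)$ and $z''\in\mathcal N(z+u)$. So $\phi(z)=\phi(z+u)$. Thus $\phi$ is invariant under the subgroup $H'$ generated by the ordinary directions.

Next let $y$ be a direction of the system of $c$. By (P2), for every $z$ there is an ordinary $w$ such that $z+w$ and $z+w+y$ are good and lie on the same cycle. So $\phi$ is also invariant under $y$.

Suppose that $\phi(z)\ne\phi(z+u)$ for some $z$ and some $u\in B$. Then $u\ne\pm v$ and $H'\ne H$, so $|H'|>C_0d$ by (H). By (P2) and double counting, at least $\pi'|H'|/2$ points $x\in z+H'$ satisfy $x,x+u\in X_c$. For all but $2\delta d$ of them, $(x,u)$ is usable and both points are good. Each such pair crosses $W$. This is a contradiction, as $\pi'C_0/2>C_1+2\delta$. Hence $\phi$ is constant on each coset of $H$.

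Finally, consider a bundle of $T_c$ whose direction $t$ does not belong to the system of $c$. By Section~\ref{sec:light} or~\ref{sec:serve}, there is an $x$ in its lower coset such that $x$ and $x+t$ lie on one cycle of colour $c$. Consider the initial cycles through these two points if $c$ is special, and the maximal undamaged paths of colour $c$ through them if $c$ is regular. Each of these uses only directions of the system of $c$. Each also contains a good point, since $L/2000>C_1/\delta$. So $\phi(x)=\phi(x+t)$.

Thus $\phi$ is constant on $\Gamma$. But every cycle of colour $c$ contains a good point, so $W\in\{\emptyset,\Gamma\}$. This contradiction proves the claim.

\medskip
For each regular or special colour $c$, let $J_c$ be the multigraph whose vertices are the cycles of colour $c$ and whose edges are the gadgets for $c$. A gadget based on $(x,u)$ joins the cycles through $x$ and $x+u$. Two gadgets, possibly for different colours, are in conflict if they share an edge of $G$.

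Suppose we are given an edge of $G$ and its position within a gadget. This determines one of $v_c,u,w,w'$ up to sign, and the other three then determine $x$. So every edge lies in at most $2Kd^3$ gadgets, and every gadget is in conflict with at most $\Delta:=2K^2d^3$ others. By Claim~\ref{cut}, every edge cut of $J_c$ has size at least $C_1d\cdot d^2/2=4\Delta$. So Theorem~\ref{AB} gives spanning trees of all the $J_c$ whose gadgets are pairwise edge-disjoint.

Apply these gadgets one after another, omitting any gadget whose two cycles have already been merged. By disjointness, the edges of each gadget still have their required colours when it is reached. Each application makes every colour coarser. So at the end every regular or special colour is a single cycle, and so is $F_0$ if it exists. These are $\lfloor d/2\rfloor$ edge-disjoint Hamilton cycles of $G$, which completes the proof of Theorem~\ref{main}.

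\end{document}
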